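# The p-adic Borel extension theorem from a three-circles inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the p-adic Borel extension theorem of Oswal, Shankar and Zhu for Shimura varieties of abelian type. On an annulus, the Hodge–Tate norm on the Hodge bundle satisfies Hadamard's three-circles inequality up to a constant independent of the annulus. This rules out both essential singularities and points of indeterminacy. The argument does not distinguish good from bad reduction. With one further known input it applies to every Shimura variety at every prime.

## 1. Introduction

Let $F$ be a complete discretely valued extension of $\mathbb Q_p$, with $|p|=1/p$. Let $D$ be the closed unit disc over $F$, with coordinate $t$, and let $D^\times=D\setminus\{0\}$. We use the same letter for a variety and its analytification. A Shimura variety has *torsion-free level* if its complex components are quotients of a Hermitian symmetric domain by torsion-free arithmetic groups of automorphisms.

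**Theorem 1** ([OSZ, Theorem 1.1]). *Let $S$ be a Shimura variety of abelian type with torsion-free level, defined over a number field contained in $F$. Let $X$ be a smooth rigid-analytic variety over $F$. Then every analytic map $D^\times\times X\to S$ over $F$ extends to an analytic map $D\times X\to S^{\mathrm{BB}}$ into the Baily–Borel compactification.*

This is the p-adic analogue of Borel's theorem [Bo].

**Previous proofs.** Oswal, Shankar and Zhu first show that the reduction type is constant, using ℓ-adic monodromy and Patel's description of formal models of annuli. They reduce to good reduction through boundary charts and lift the map to a Rapoport–Zink space. They extend the lift using the logarithmic Riemann–Hilbert correspondence [DLLZ], Shimizu's monodromy theorem, and results of de Jong and Hartl on period maps.

Oswal and Pappas [OP] streamline the last step and generalize it to local Shimura varieties. They still use [DLLZ] and Shimizu's theorem. Bakker, Oswal, Shankar and Yao [BOSY] avoid Rapoport–Zink spaces and treat all Shimura varieties, for sufficiently large $p$. They keep the analysis of reduction types, and use integral canonical models, Fontaine–Laffaille modules and prismatic $F$-crystals.

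**What is new.** Our proof of Theorem 1 uses none of these steps. From p-adic Hodge theory it needs two classical estimates of Tate and Ax, the acyclicity of affinoid perfectoids, and the Hodge–Tate sequence of abelian varieties with its usual integral bound. These are stated in §2. We prove the following criterion, whose terms are also defined there.

**Theorem 2.** *Let $\bar S$ be a projective variety over $F$ and let $S\subset\bar S$ be Zariski open. Suppose that some ample line bundle on $\bar S$ has a bounded Hodge–Tate presentation over $S$. Then for smooth $X$, every analytic map $D^\times\times X\to S$ extends uniquely to $D\times X\to\bar S$.*

Sections 3–5 prove Theorem 2, and §6 checks its hypothesis in abelian type. Section 7, which is not needed for Theorem 1, checks it for all Shimura varieties. This removes the restriction on $p$ from the Shimura case of [BOSY].

**The idea.** The Hodge bundle is a quotient of $\mathbb L\otimes\hat{\mathcal O}$ for a $\mathbb Z_p$-local system $\mathbb L$. Over the cyclotomic–Kummer tower of an annulus, a generator $s$ has a unique lift $\tilde s$ fixed by the cyclotomic Galois group. At Gauss points, $\tilde s$ is a shortest lift up to a uniform constant. The coordinates of $\tilde s$ are limits of analytic functions, so they obey the three-circles inequality. Hence so does the norm of $s$, up to that constant.

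Several ingredients are borrowed. Pila, Shankar and Tsimerman [PST, §7] used norms on the graded pieces of the Hodge–Tate filtration to define heights. Splitting that filtration over a Kummer tower goes back to Tate, Hyodo and Faltings. The growth function in §4 is that of non-archimedean Nevanlinna theory, as in [CR]. In §5 we first extend meromorphically, by E. E. Levi's classical method, and then remove the indeterminacy. The same two stages occur in [BOSY], where the second uses [DLLZ].

## 2. Definitions and quoted results

We use the pro-étale site of [S1] and its completed structure sheaf $\hat{\mathcal O}$. A *geometric point* is a map from $\operatorname{Spa}(C,\mathcal O_C)$ with $C$ complete and algebraically closed. The absolute value of a vector is the largest absolute value of its coordinates.

**Definition.** A *Hodge–Tate presentation* of a line bundle $\omega$ on a rigid space $Y$ consists of a local system $\mathbb L$ of finite free $\mathbb Z_p$-modules on $Y$, a filtration by $\hat{\mathcal O}$-submodules
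$$\mathbb L\otimes\hat{\mathcal O}=W^0\supset W^1\supset\dots\supset W^{\ell+1}=0,$$
and isomorphisms $W^i/W^{i+1}\cong E_i\otimes\hat{\mathcal O}(i)$. Here the $E_i$ are vector bundles on $Y$, $E_0=\omega$, and $(i)$ is the Tate twist.

At a geometric point $y$, give $\mathbb L_y\otimes C$ the norm $\|\cdot\|$ with unit ball $\mathbb L_y\otimes\mathcal O_C$. The *Hodge–Tate norm* $\|\cdot\|_{\mathrm{HT}}$ on $\omega_y$ is the quotient norm. For a section of $\omega$, its value depends only on the image of $y$ in $Y$.

The filtration is locally split. So presentations can be pulled back, tensored, and extended to a larger ground field, and the Hodge–Tate norm is compatible with these operations.

Now let $\omega$ be a line bundle on a projective variety $\bar S$, and let $S\subset\bar S$ be open. Choose a continuous metric on $\omega$ over the compact Berkovich space of $\bar S$, for instance one given by an integral model. A presentation of $\omega|_S$ is *bounded* if the ratio of $\|\cdot\|_{\mathrm{HT}}$ to this metric lies between two positive constants on $S$. The choice of metric does not matter. We call $(\bar S,S)$ *HT-ample* if it satisfies the hypothesis of Theorem 2.

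We quote four results.

**(T) Tate** [Ta, §3.1, Proposition 7]. Suppose that $F$ has algebraically closed residue field and contains $\mu_{2p}$. Let $K$ be the completion of $F_\infty=F(\mu_{p^\infty})$. Let $\gamma$ be a topological generator of $\Gamma=\operatorname{Gal}(F_\infty/F)\cong\mathbb Z_p$, and let $\chi$ be the cyclotomic character. For $i\ne0$, the operator $\chi(\gamma)^i\gamma-1$ on $K$ is bijective with bounded inverse.

**(A) Ax** [Ax, Proposition 1]. Let $L$ be any complete valued extension of $\mathbb Q_p$, with completed algebraic closure $C$. For $a\in C$,
$$\operatorname{dist}(a,L)\le p^2\sup_{\sigma\in\operatorname{Gal}(\bar L/L)}|\sigma a-a|.$$
Ax states this for $a\in\bar L$, with a constant at most $p^2$. It extends to $C$ by density.

**(P) Affinoid perfectoids** [S1, Lemmas 4.5, 4.6, 4.10]. If $V=\varprojlim\operatorname{Sp}R_k$ is affinoid perfectoid, then $\hat{\mathcal O}(V)$ is the completion of $\varinjlim R_k$ for the supremum norm, and $H^1(V,\hat{\mathcal O})=0$. A tower of finite étale covers of $V$ is again affinoid perfectoid.

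**(H) The Hodge–Tate sequence.** Let $\mathcal A$ be the moduli space over $\mathbb Q_p$ of principally polarized abelian varieties of dimension $g$, with a full level structure of order at least $3$ and prime to $p$. The universal abelian scheme $A$ has an exact sequence ([S1, Theorem 8.8], [CS, §2.2])
$$0\to\operatorname{Lie}A\otimes\hat{\mathcal O}(1)\to T_pA\otimes\hat{\mathcal O}\to(\operatorname{Lie}A^\vee)^\vee\otimes\hat{\mathcal O}\to0 .$$
At a geometric point, $\operatorname{Lie}A_y$ thus has two norms. One is induced by $T_pA_y\otimes\mathcal O_C$. The other comes from the semi-abelian model of $A_y$ over $\mathcal O_C$. Their ratio lies between two positive constants independent of $y$.

This bound is Fargues's theorem that the integral Hodge–Tate complex of a $p$-divisible group over $\mathcal O_C$ has cohomology killed by a fixed power of $p$ [Fa, Théorème II.1.1]. It applies to $A_y$, whatever the reduction, by [S2, Proposition III.3.1]. Compare [S2, Theorem III.3.18] and its proof.

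## 3. The three-circles inequality

Let $\eta_r$ be the Gauss point of radius $r$, given by $|\sum a_mt^m|_r=\max|a_m|r^m$.

**Proposition 3.** *Let $U=\{\rho\le|t|\le1\}$, where $\rho\in|F^\times|$ and $\rho<1$. Let $\omega$ be a line bundle on $U$ with a generator $s$ and a Hodge–Tate presentation, with $\mathbb L$ of rank $N$ and $W^{\ell+1}=0$. Let $h(r)$ be the value of $\|s\|_{\mathrm{HT}}$ at $\eta_r$. Then*
$$h(\rho^\theta)\le c\,h(\rho)^\theta\,h(1)^{1-\theta}\qquad(0<\theta<1),$$
*where $c$ depends only on $F$, $N$ and $\ell$.*

*Proof.* Extending scalars does not change $h$. We may therefore replace $F$ by a fixed complete discretely valued extension satisfying the hypotheses of (T). Let $\kappa_0\ge1$ bound the norms of the inverses in (T) for $1\le i\le\ell$, and put $\kappa=p^2\kappa_0$. We show that $c=\kappa^N$ works.

**Step 1: an invariant lift of $s$.** Let $U_k\to U$ be the finite étale cover obtained by adjoining $\mu_{p^k}$ and $t^{1/p^k}$. Then $\tilde U=\varprojlim U_k$ is affinoid perfectoid, being the rational subset $|t|\ge\rho$ of the perfectoid unit disc over $K$. Its ring of functions is
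$$\tilde R=\Big\{\sum_{q\in\mathbb Z[1/p]}a_qt^q\ :\ a_q\in K,\ \ |a_q|\max(1,\rho^q)\to0\Big\}.$$
The group $\Gamma$ acts on $\tilde U$ over $U$, through the coefficients $a_q$.

The $E_i$ are free, because $\mathcal O(U)$ is a principal ideal domain. By (P) and induction, $H^1(\tilde U,W^i)=0$ for all $i$. So the modules $M^i=W^i(\tilde U)$ satisfy
$$M^i/M^{i+1}\cong\tilde R(i)^{\operatorname{rk}E_i}.$$
For $1\le i\le\ell$, the operator $\gamma-1$ is bijective on $\tilde R(i)$, by (T) applied to each coefficient. Hence it is bijective on $M^1$. It follows that $s\in M^0/M^1$ has a unique $\gamma$-invariant lift $\tilde s\in M^0$. Since $\Gamma$ is commutative, uniqueness shows that all of $\Gamma$ fixes $\tilde s$.

**Step 2: the lift is nearly shortest at Gauss points.** Fix $r\in[\rho,1]$. Let $C$ be a completed algebraic closure of the completed residue field of $\eta_r$, and let $y$ be any lift to $\tilde U$ of the resulting geometric point. We claim that
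$$h(r)\le\|\tilde s(y)\|\le\kappa^Nh(r).\tag{1}$$
The first inequality holds by the definition of the quotient norm.

Let $L\subset L'$ be the closures in $C$ of $F(t^{1/p^\infty})$ and $F_\infty(t^{1/p^\infty})$. The absolute value on $F_\infty(t^{1/p^\infty})$ is the Gauss norm of radius $r$. Indeed, this field is Galois over $F(t)$, all extensions of $|\cdot|_r$ to it are conjugate, and the Galois group preserves the Gauss norm. In particular $\gamma$ acts isometrically on $L'$, and it extends to an element of $\mathcal G=\operatorname{Gal}(\bar L/L)$.

The group $\mathcal G$ acts semilinearly and isometrically on $\mathbb L_y\otimes C$ and preserves the fibres $W^i_y$. It fixes $\tilde s(y)$, because it fixes the roots of $t$ and so moves $y$ only through $\Gamma$. For a vector $w$ in a normed space with an isometric $\mathcal G$-action, put
$$\operatorname{osc}(w)=\sup_{\sigma\in\mathcal G}\|\sigma w-w\|.$$
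This satisfies the ultrametric inequality, and $\operatorname{osc}(w)\le\|w\|$.

We first show that
$$|a|\le\kappa\operatorname{osc}(a)\qquad\text{for }a\in C(i),\ 1\le i\le\ell.\tag{2}$$
After multiplying by the conjugates of its denominator, any $b\in F_\infty(t^{1/p^\infty})$ has the form $P/Q$, where $P$ and $Q$ are polynomials in some $t^{1/p^k}$ and $Q$ has coefficients in $F$. Applying (T) to the coefficients of $P$ gives $|b|\le\kappa_0|\chi(\gamma)^i\gamma b-b|$. By density, $|b|\le\kappa_0\operatorname{osc}(b)$ for all $b\in L'(i)$.

Now suppose $\operatorname{osc}(a)<\varepsilon$. The absolute Galois group of $L'$ lies in $\mathcal G$ and acts trivially on $\mathbb Z_p(1)$. So (A) gives $b\in L'(i)$ with $|a-b|<p^2\varepsilon$. Then $\operatorname{osc}(b)<p^2\varepsilon$, so $|b|<\kappa\varepsilon$, and hence $|a|<\kappa\varepsilon$. This proves (2).

Bases of the $E_i$ refine the filtration of $W_y^1$ to a $\mathcal G$-stable flag $0=H_0\subset H_1\subset\dots\subset W^1_y$. Each $H_d/H_{d-1}$ is isomorphic to some $C(i)$ with $1\le i\le\ell$. We show by induction on $d$ that
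$$\|w\|\le\kappa^d\operatorname{osc}(w)\qquad\text{for }w\in H_d.\tag{3}$$
Suppose $\operatorname{osc}(w)<\varepsilon$. The quotient norm on the line $H_d/H_{d-1}$ is a constant multiple of the absolute value, so (2) holds for it. Thus $w=w'+z$ with $w'\in H_{d-1}$ and $\|z\|<\kappa\varepsilon$. Then $\operatorname{osc}(w')<\kappa\varepsilon$, so $\|w'\|<\kappa^d\varepsilon$ by induction. This gives (3).

Finally, any lift $v\in\mathbb L_y\otimes C$ of $s(y)$ has the form $v=\tilde s(y)+w$ with $w\in W_y^1$. Since $\tilde s(y)$ is invariant, $\operatorname{osc}(w)=\operatorname{osc}(v)\le\|v\|$. By (3), $\|w\|\le\kappa^N\|v\|$, and so $\|\tilde s(y)\|\le\kappa^N\|v\|$. Taking the infimum over $v$ proves (1).

**Step 3: convexity.** Call a function $\psi:[\rho,1]\to\mathbb R_{\ge0}$ *Hadamard* if $\psi(\rho^\theta)\le\psi(\rho)^\theta\psi(1)^{1-\theta}$ for $0<\theta<1$. The functions $|a|r^m$ are Hadamard, and the property is preserved by maxima, positive powers and pointwise limits. In particular $r\mapsto|a|_r$ is Hadamard for every $a\in\mathcal O(U)$.

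Let $V_k\to U_k$ be the finite étale cover parametrizing bases of $\mathbb L/p^k$, and let $V=\varprojlim V_k$. For $b\in\hat{\mathcal O}(V)$, let $|b|_r$ be the supremum of $|b(y)|$ over the points $y$ above $\eta_r$. If $b\in\mathcal O(V_k)$ has characteristic polynomial $T^e+a_1T^{e-1}+\dots+a_e$ over $\mathcal O(U)$, the Newton polygon gives
$$|b|_r=\max_j|a_j|_r^{1/j}.$$
So $r\mapsto|b|_r$ is Hadamard. By (P), such $b$ are uniformly dense in $\hat{\mathcal O}(V)$, so the same holds for all $b\in\hat{\mathcal O}(V)$.

On $V$ the local system $\mathbb L$ has a tautological basis. Let $b_1,\dots,b_N\in\hat{\mathcal O}(V)$ be the coordinates of $\tilde s$. Then $\psi(r)=\max_j|b_j|_r$ is Hadamard, and (1) gives $h\le\psi\le\kappa^Nh$. The proposition follows. ∎

## 4. The punctured disc

In this section and the next, $(\bar S,S)$ is HT-ample. After taking a tensor power, we may assume that $\bar S\subset\mathbb P^n$ and that $\mathcal O(1)$ has a bounded presentation over $S$. Let $z_0,\dots,z_n$ be the homogeneous coordinates. We use the metric $\|z_j\|=|z_j|/\max_i|z_i|$.

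**Proposition 4.** *Every analytic map $f:D^\times\to S$ can be written as $[\varphi_0:\dots:\varphi_n]$, where the $\varphi_j\in F\langle t\rangle$ have no common zero on $D$. Every such vector $\varphi$ satisfies*
$$\sup_{\tau\in D}|\varphi(\tau)|\le c_F\,|\varphi(0)|,\tag{4}$$
*where $c_F$ is independent of $f$.*

*Proof.* We may assume that $f^*z_0$ is not identically zero. It has finitely many zeros in each closed annulus. So the product $\varphi_0=\prod_a(1-a/t)$ over its zeros $a\in\bar F$, taken with multiplicity, converges to a function on $D^\times$ defined over $F$. This function has the same divisor as $f^*z_0$. Therefore $s=f^*z_0/\varphi_0$ generates $f^*\mathcal O(1)$, and $f^*z_j=\varphi_js$ for functions $\varphi_j\in\mathcal O(D^\times)$ with no common zero.

Take any generator $s$ and the corresponding vector $\varphi$. Write $\varphi=\sum_{m\in\mathbb Z}a_mt^m$ with $a_m\in F^{n+1}$, and put
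$$G(r)=\max_m|a_m|r^m .$$
The norm of $s$ at $\eta_r$ in the chosen metric is $1/G(r)$. By boundedness, $h(r)G(r)$ lies between two positive constants independent of $f$, $s$ and $r$. So Proposition 3 gives a constant $c_F$ such that
$$G(\rho)^\theta\,G(1)^{1-\theta}\le c_F\,G(r)\qquad\text{whenever }\rho\in|F^\times|,\ \ \rho<r=\rho^\theta<1.$$
Suppose $a_m\ne0$. Then $G(\rho)^\theta\ge|a_m|^\theta r^m$. Fix $r$ and let $\rho\to0$, so that $\theta\to0$. We obtain
$$r^m\,G(1)\le c_F\,G(r)\qquad(0<r<1).\tag{5}$$
For a fixed $r$, this bounds $m$ from below. Multiplying $\varphi$ by a power of $t$, we can arrange that the least $m$ with $a_m\neq0$ is $0$. This proves the first assertion. For any such $\varphi$, taking $m=0$ and $r\to0$ in (5) gives $G(1)\le c_F|a_0|$, which is (4). ∎

The proposition also applies over each finite extension $F'$ of $F$, with a constant $c_{F'}$.

## 5. Proof of Theorem 2

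Let $f:D^\times\times X\to S$ be analytic. An extension of $f$ to a map $D\times X\to\mathbb P^n$ is unique and lands in $\bar S$, because $\{t=0\}$ is a nowhere dense analytic subset of a smooth space. So the problem is local on $X$, and we may assume that $X=\operatorname{Sp}B$ is a connected affinoid. Then $B$ is a regular domain. It suffices to extend $f$ over $D_\rho\times X$ for some closed disc $D_\rho$ about $0$.

We use the following fact twice.

> (∗) If $F'/F$ is finite and $0\ne b\in B$, the zero set of $b$ is closed and nowhere dense in the complete metric space $X(F')$.

Indeed, near each of its points $X(F')$ is a polydisc. On it $b$ is given by a power series, which is nonzero because $B$ is a domain.

**Step 1: a circle on which $f$ avoids a hyperplane.** Let $x$ be a Berkovich point of $X$. Some $f^*z_j$ is not identically zero on the fibre over $x$, and so has finitely many zeros on each closed annulus in that fibre. Choose $\rho\le1$ in $|\bar F^\times|$ such that none of these zeros lies on the circle $\Sigma=\{|t|=\rho\}$.

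The zero locus of $f^*z_j$ in $\Sigma\times X$ is compact, and its image in $X$ misses $x$. So the image misses an affinoid neighbourhood of $x$. Finitely many such neighbourhoods cover $X$. After localizing and renumbering, we may assume that $f^*z_0$ has no zero on $\Sigma\times X$. There we have expansions
$$u_j:=f^*(z_j/z_0)=\sum_{m\in\mathbb Z}b_{j,m}t^m,\qquad b_{j,m}\in B.$$

**Step 2: $f$ is meromorphic.** Let $B_0\subset B$ be the countable subring generated by the $b_{j,m}$. Choose a finite extension $F'$ with $X(F')\neq\emptyset$. By (∗) and Baire's theorem, there is a point $x\in X(F')$ at which evaluation $B_0\to F'$ is injective.

By Proposition 4, the $u_j(\cdot,x)$ are quotients of elements of $F'\langle t\rangle$. By Weierstrass preparation, there is a nonzero polynomial over $F'$, of degree $e$ say, whose product with each $u_j(\cdot,x)$ has no negative powers of $t$. In other words, the linear system
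$$\sum_{k=0}^eP_k\,b_{j,m-k}=0\qquad(0\le j\le n,\ m<0)$$
in the unknowns $P_0,\dots,P_e$ has a nonzero solution in the extension $F'$ of $\operatorname{Frac}B_0$. It therefore has one in $\operatorname{Frac}B_0$, and after clearing denominators, in $B_0$.

Put $P=\sum P_kt^k\in B[t]$ and $\varphi_j=Pu_j$. The $\varphi_j$ have no negative powers of $t$, so they lie in the regular domain $R=\mathcal O(D_\rho\times X)$. Also $\varphi_0=P\ne0$. The relations
$$\varphi_i\,f^*z_j=\varphi_j\,f^*z_i\tag{6}$$
hold on $\Sigma\times X$. By the identity principle they hold on the smooth connected space $D_\rho^\times\times X$.

**Step 3: there is no indeterminacy.** It remains to show that the rational map $[\varphi_0:\dots:\varphi_n]$ from $\operatorname{Spec}R$ to $\mathbb P^n$ is defined at each closed point $\xi$. By (6), the resulting morphism then extends $f$.

The local ring at $\xi$ is factorial. Divide the $\varphi_j$ by their greatest common divisor, which preserves (6). On a Zariski neighbourhood of $\xi$, their common zero locus $Z$ now has codimension at least $2$. Near a point with $t\ne0$, some $f^*z_i$ is invertible, and (6) shows that $Z$ is cut out there by the single function $\varphi_i$. By the codimension bound, $Z$ is empty there. Hence $Z\subset\{t=0\}$.

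Suppose that $\xi\in Z$, so $\xi=(0,x_0)$. Choose $\tau\in F^\times$ and a connected affinoid neighbourhood $X'$ of $x_0$ such that $D_{|\tau|}\times X'$ lies in our Zariski neighbourhood. Let $F'$ be the residue field of $x_0$.

Since $Z$ has codimension at least $2$, the vector $\varphi(0,\cdot)$ is not identically zero on $X'$. By (∗), there are points $x_k\in X'(F')$ with $x_k\to x_0$ and $\varphi(0,x_k)\ne0$. Apply (4) over $F'$ to the vectors $\varphi(\tau t,x_k)$. This gives
$$|\varphi(\tau,x_k)|\le c_{F'}\,|\varphi(0,x_k)|\longrightarrow0 .$$
Thus $(\tau,x_0)\in Z$, which contradicts $Z\subset\{t=0\}$. ∎

## 6. Proof of Theorem 1

By Theorem 2, it suffices to show that $(S^{\mathrm{BB}},S)$ is HT-ample.

**Lemma 5.** *Let $q:\bar T\to\bar S$ be a finite morphism of normal projective varieties. Let $S\subset\bar S$ and $T\subset q^{-1}(S)$ be open.*

1. *If $(\bar S,S)$ is HT-ample, so is $(\bar T,T)$.*
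2. *The converse holds if $q$ is surjective, $T=q^{-1}(S)$, and $T\to S$ is étale.*

*Proof.* For (1), pull back the ample bundle and its presentation.

For (2), we may assume that both varieties are connected. By (1), we may replace $\bar T$ by its normalization in a Galois closure. Then $T\to S$ is an étale Galois cover, with group $\Delta$ say. Let $\lambda$ be an ample bundle on $\bar T$ with a bounded presentation. Its norm $\omega=\operatorname{Nm}_q\lambda$ satisfies
$$q^*\omega=\bigotimes_{\delta\in\Delta}\delta^*\lambda,$$
so $\omega$ is ample. The tensor product of the presentations of the $\delta^*\lambda$ is a bounded presentation of $q^*\omega$. It is $\Delta$-equivariant, by permutation of the factors. Local systems, subsheaves and vector bundles satisfy finite étale descent, so it descends to a presentation of $\omega|_S$. This presentation is bounded, since its pullback to $T$ is. ∎

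Applying (2) to $\bar S_{F'}\to\bar S$ shows that HT-ampleness may be checked after a finite extension $F'/F$.

**The Siegel case.** Let $\mathbb V=(T_pA)^\vee(1)$. Dualizing and twisting (H) gives
$$0\to\operatorname{Lie}A^\vee\otimes\hat{\mathcal O}(1)\to\mathbb V\otimes\hat{\mathcal O}\to(\operatorname{Lie}A)^\vee\otimes\hat{\mathcal O}\to0 .$$
The induced filtration for $\mathbb L=\bigwedge^g\mathbb V$ is a presentation of $\omega=\det(\operatorname{Lie}A)^\vee$, with
$$E_i=\textstyle\bigwedge^i\operatorname{Lie}A^\vee\otimes\bigwedge^{g-i}(\operatorname{Lie}A)^\vee .$$
By [FC, Theorem V.2.5], $\omega$ extends to an ample bundle on the minimal compactification over $\mathbb Z_p$. Its pullback to a toroidal compactification is the Hodge bundle of the universal semi-abelian scheme. The resulting model metric on $\omega_y$ is therefore the one given by the semi-abelian model of $A_y$. The bound in (H), after taking duals and determinants, says that the presentation is bounded. So $(\mathcal A^{\mathrm{BB}},\mathcal A)$ is HT-ample.

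**Abelian type.** Let $\Lambda\backslash\mathcal H^+$ be a connected component of $S_{\mathbb C}$. By the definition of abelian type, there is a Shimura datum $(G_1,\mathcal H_1)$ that has the same adjoint datum and embeds in a Siegel datum. Identify $\mathcal H^+$ with a component of $\mathcal H_1$. A sufficiently small congruence subgroup $\Lambda_1\subset G_1^{\mathrm{der}}(\mathbb Q)$ gives maps
$$\Lambda\backslash\mathcal H^+\longleftarrow\Lambda_1\backslash\mathcal H^+\longrightarrow\mathcal A_{\mathbb C}.$$
The left map is a finite étale cover, because $\Lambda$ is torsion-free. It is standard that both maps extend to finite morphisms of Baily–Borel compactifications and are defined over $\bar{\mathbb Q}$; see [De, §2.7], [Pi, §12.3] and [S2, §IV.1].

Pass to a finite extension of $F$ over which all the components and maps are defined. Lemma 5(1) applies to the right map, and then Lemma 5(2) applies to the left map. Hence $(S^{\mathrm{BB}},S)$ is HT-ample, and Theorem 1 is proved. ∎

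## 7. Complement: arbitrary Shimura varieties

**Theorem 6.** *Theorem 1 holds for every Shimura variety with torsion-free level and every prime $p$.*

Here (H) must be replaced by a deeper result, which does rest on [DLLZ]. Let $S$ be attached to a group $G$ and have neat level. Let $S^{\mathrm{tor}}$ be a smooth projective toroidal compactification with normal crossings boundary. Let $\mathbb V$ be the local system attached to a $\mathbb Z_p$-lattice in $\operatorname{Lie}G^{\mathrm{ad}}_{\mathbb Q_p}$ that is stable under the level subgroup. Let $\mathcal V$ be the canonical extension of the corresponding filtered automorphic bundle, so that $\operatorname{gr}^1\mathcal V=\Omega^1(\log)$.

**(H′)** ([DLLZ]; see [RC, Lemma 2.2.4 and §4.2].) After a finite extension of $F$, the sheaf $\mathbb V\otimes\hat{\mathcal O}$ on the pro-Kummer-étale site of $S^{\mathrm{tor}}$ has an increasing filtration with graded pieces $\operatorname{gr}^j\mathcal V\otimes\hat{\mathcal O}(-j)$ for $j=-1,0,1$.

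*Proof of Theorem 6.* By Lemma 5, we may assume that the level is neat and enlarge $F$ when checking HT-ampleness. Let $d=\dim S$ and $\mathbb L=\bigwedge^d(\mathbb V(1))$. By (H′), there is a surjection
$$\alpha:\mathbb L\otimes\hat{\mathcal O}\to\Omega^d(\log)\otimes\hat{\mathcal O}$$
on $S^{\mathrm{tor}}$. Over $S$, the exterior power filtration makes it a Hodge–Tate presentation.

Since $S^{\mathrm{tor}}$ is quasi-compact, it is covered by finitely many log affinoid perfectoids on which $\mathbb L$ and $\Omega^d(\log)$ are trivial and $\alpha$ is split. On each of them, $\alpha$ is a row of functions generating the unit ideal. So $|\alpha|$ lies between two positive constants, and the Hodge–Tate norm is comparable to a continuous metric on $\Omega^d(\log)$ over $S^{\mathrm{tor}}$.

A positive power of $\Omega^d(\log)$ is the pullback of an ample bundle on $S^{\mathrm{BB}}$ [Mu, Proposition 3.4]. Hence $(S^{\mathrm{BB}},S)$ is HT-ample, and Theorem 2 applies. ∎

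The discreteness of the valuation is essential in (T). We make no claim about maps defined only over $\mathbb C_p$.
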